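\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\CC}{\mathcal C}
\newcommand{\GG}{\mathbb G}
\newcommand{\eps}{\epsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Id}{\operatorname{Id}}

\title[The Lawson--Osserman conjecture]{The Lawson--Osserman conjecture fails in dimension three and codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Minimal surface system, Lawson--Osserman conjecture, differential relations, convex integration, non-stationary Lipschitz weak solutions}

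\begin{document}

\begin{abstract}
We construct Lipschitz weak solutions $U\colon\R^3\to\R^2$ of the minimal surface system whose graphs are not stationary. This disproves a 1977 conjecture of Lawson and Osserman in every dimension $n\ge3$ and codimension $m\ge2$. In all other cases the conjecture is known to be true. The solutions are smooth on an open set of full measure, and they approximate uniformly, with the same boundary values, any smooth map whose gradient is close to a certain matrix. In particular, the system is not weakly closed. The proof is by convex integration. Besides laminates, it uses a new building block in which the level sets of one component have high genus.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

We consider the minimal surface system
\begin{equation}\label{MSS}
\dv\big(\sqrt{\det g}\;DU\,g^{-1}\big)=0\quad\text{in }\Omega,\qquad g=\Id+DU^TDU,
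\end{equation}
for a map $U$ from an open set $\Omega\subset\R^n$ to $\R^m$. It is the Euler--Lagrange equation of the polyconvex functional $\int\sqrt{\det g}\,dx$, the area of the graph. A locally Lipschitz map is a \emph{weak solution} if it satisfies \eqref{MSS} in the sense of distributions. It is \emph{stationary} if it also satisfies the equation of inner variations,
\begin{equation}\label{inner}
\dv\big(\sqrt{\det g}\;g^{-1}\big)=0 .
\end{equation}
Smooth solutions are stationary. Lawson and Osserman \cite[Conjecture 2.1]{LO77} conjectured that all locally Lipschitz weak solutions are stationary.

The regularity theory of minimal graphs depends on \eqref{inner} through the monotonicity formula. For example, stationary Lipschitz maps are smooth if $n\le3$ \cite{Ba79,FC80}. If $m=1$ or $n=1$, the integrand is convex and the conjecture follows from the classical theory. Hirsch, Mooney and Tione proved it for $n=2$ \cite{HMT1}, and showed that in the plane weak limits of equi-Lipschitz solutions are solutions \cite[Theorem 1.3]{HMT2}. Both papers raise the case $n\ge3$ as an open problem. It is known under bounds on the $2$-dilation of $U$ \cite{TW26}; see \cite{Di26} for related questions on viscosity solutions.

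For general elliptic integrands, weak solutions can be very irregular. M\"uller and \v Sver\'ak \cite{MSv03} and Sz\'ekelyhidi \cite{Sz04} found quasiconvex and polyconvex energies with Lipschitz critical points that are nowhere $C^1$. Liao and Yan \cite{LY26}, following \cite{GKY26}, obtained such solutions for all $m,n\ge2$ from a structural condition on the equation. These examples rest on $T_N$-configurations, and the energy is designed so as to contain one.

In this paper we carry out convex integration for the area itself.

\begin{theorem}\label{main}
There exist $P\in\R^{2\times3}$ and $r_0,C_*>0$ with the following property. Let $\Omega\subset\R^3$ be open, and let $\bar U\in C^\infty(\Omega;\R^2)$ satisfy $|D\bar U-P|<r_0$. Then, for every $\delta>0$, there is a weak solution $U\colon\Omega\to\R^2$ of \eqref{MSS} such that
\begin{itemize}
\item[(a)] $|DU|\le C_*$ and $|U-\bar U|<\delta$ in $\Omega$, and $U-\bar U=0$ on $\partial\Omega$;
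\item[(b)] $U$ is smooth on an open subset of $\Omega$ of full measure;
\item[(c)] $U$ is not stationary in any ball of radius $\delta$ contained in $\Omega$.
\end{itemize}
\end{theorem}

This decides the conjecture for every pair $(n,m)$.

\begin{theorem}\label{main2}
For maps from a ball in $\R^n$ to $\R^m$, the following are equivalent:
\begin{itemize}
\item[(i)] every Lipschitz weak solution of \eqref{MSS} is stationary;
\item[(ii)] every uniform limit of equi-Lipschitz weak solutions is a weak solution;
\item[(iii)] $n\le2$ or $m=1$.
\end{itemize}
\end{theorem}

\begin{remark}
(i) With $\Omega=\R^3$ and $\bar U=Px$ we obtain non-affine entire Lipschitz solutions at bounded distance from a linear map. Thus the three-dimensional Bernstein theorem of \cite{Ba79,FC80} fails for weak solutions. So does uniqueness for affine boundary data.

(ii) Closed $\mathcal H^2$-null sets are removable for \eqref{inner}, so the singular set of $U$ has positive $\mathcal H^2$-measure. By (b) it is Lebesgue null. We make no claim about nowhere $C^1$ solutions or $T_N$-configurations for the area.
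\end{remark}

\begin{proof}[Proof of Theorem \ref{main2}]
If (iii) holds, then (i) and (ii) follow from strict convexity when $\min\{m,n\}=1$, and from the results of \cite{HMT1,HMT2} stated above when $n=2$. Let $(n,m)=(3,2)$. Theorem \ref{main}(c) contradicts (i). The map $\bar U=Px+t|x|^2e_1$, with $t>0$ small, is not a solution, so Theorem \ref{main}(a) contradicts (ii). For $n\ge3$ and $m\ge2$, add dummy variables and zero components.
\end{proof}

To prove Theorem \ref{main}, we write $U=(\eta^{-1/2}u,\eps v)$ with $0<\eta\ll\eps\ll1$. For $p,q\in\R^3$ put
\[
W=\big(|p|^2+\eps^2|p\times q|^2+\eta+\eps^2\eta|q|^2\big)^{1/2},
\]
so that $\sqrt{\det g}=\eta^{-1/2}W(\nabla u,\nabla v)$. Let $\K=\K_{\eps,\eta}$ be the set of \emph{states} $z=(p,q,A,B)\in\R^{12}$ with $W>0$ and
\begin{equation}\label{K}
A=\partial_pW=\frac{p+\eps^2q\times(p\times q)}{W},\qquad
B=\frac{\partial_qW}{\eps^2}=\frac{\eta q+p\times(q\times p)}{W}.
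\end{equation}
As in \cite{LY26}, equation \eqref{MSS} becomes a differential relation:
\begin{equation}\label{pdr}
\dv A=\dv B=0,\qquad(\nabla u,\nabla v,A,B)\in\K\ \text{ a.e.}
\end{equation}
The set $\K$ lies in the quadric
\[
\M_\eta=\{z:\ B\cdot p=\eta\,A\cdot q\},
\]
and the whole construction must respect this constraint.

In the limit $\eps=\eta=0$, relation \eqref{pdr} says that the level sets of $u$ are minimal and that $v$ is harmonic on them. In Section \ref{s2} we use laminates to pass from a state to one in which, roughly, the gradient of $v$ along the level sets is weaker. To close the iteration we need a way back. Section \ref{s3} provides it: on level sets of high genus, the weak gradient can be confined to flat discs, where \eqref{MSS} is solved exactly. Section \ref{s4} combines the two operations.

The rank of $DU$ drops inside these discs. The block is therefore related to a known difference between two- and three-dimensional conductivity \cite{AN01,BMN04}. Its geometry is modelled on the saddle towers of Scherk and Karcher \cite{Ka88}.

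\section{Convex Integration and Laminates}\label{s2}

\subsection{Notation}
A \emph{field} is a bounded map $Z=(\nabla u,\nabla v,A,B)$ with values in $\M_\eta$ and $\dv A=\dv B=0$. It is \emph{piecewise smooth} (\emph{piecewise constant}) if it is smooth (locally constant) on an open set of full measure.

A field $Z'$ \emph{replaces} $Z$ on a bounded open set $O$ if $Z'-Z$, extended by zero, has the form $(\nabla u',\nabla v',A',B')$ on $\R^3$, where $u',v'$ are Lipschitz and vanish outside $O$, and $\dv A'=\dv B'=0$. Replacement preserves the mean over $O$. Uniformly bounded replacements can be made on countably many disjoint sets at once, and their a.e.\ limits are replacements. By scaling and Vitali's theorem, a replacement of a constant state on one bounded convex set gives one on every $O$, with the same distribution of values.

For $L\in\R^{3\times 3}$ with $\det L>0$ put
\[
L_*z=\big(L^{-T}p,\ L^{-T}q,\ LA/\det L,\ LB/\det L\big).
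\]
An orientation-preserving diffeomorphism $\Xi$ pushes a field $Z$ forward to the field $((D\Xi)_*Z)\circ\Xi^{-1}$. Rotations of the target of $U$ act by
\begin{equation}\label{rot}
R_dz=\frac{\big(p-\eps^2\eta d\,q,\ \ q+d\,p,\ \ A-\eps^2d\,B,\ \ B+\eta d\,A\big)}{\sqrt{1+\eps^2\eta d^2}},\qquad d\in\R.
\end{equation}
For $\eps,\eta>0$, these maps and the rotations of $\R^3$ generate a compact group $\GG$. It preserves $\K$, $\M_\eta$ and the class of fields.

\subsection{Convex integration lemmas}
In this subsection $\eta>0$.

\begin{lemma}\label{freeze}
Let $\mathcal O\subset\M_\eta\cap\{p\times q\ne0\}$ be bounded and relatively open. A piecewise smooth field with values in $\mathcal O$ can be replaced by a piecewise constant field with values in $\mathcal O$.
\end{lemma}

\begin{proof}
Let the field be smooth near $0$, with $Z(0)\in\mathcal O$. There is a local diffeomorphism $x+O(|x|^2)$ whose push-forward makes $u$ and $v$ affine. Cut it off to the identity between the radii $3r/4$ and $r$. This changes the field by $O(r)$.

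After a linear change of variables we then have $u=x_1$ and $v=x_2$ near $0$. The $2\times3$ matrix $S$ with rows $\eta(A-A(0))$ and $B-B(0)$ satisfies $S_{12}=S_{21}$. For $i,j\le2$ put
\[
\Sigma_{ij}=\int_0^{x_3}S_{ij}\,dx_3-\delta_{ij}\int_0^{x_i}S_{i3}|_{x_3=0}\,dx_i=O(|x|^2).
\]
Then $S_{ij}=\partial_3\Sigma_{ij}$ and $S_{i3}=-\sum_j\partial_j\Sigma_{ij}$. Conversely, every symmetric $\Sigma$ defines a field by these formulas. Cutting $\Sigma$ off to zero, we make the field constant on the ball of radius $r/4$, with an error $O(r)$.

By Vitali's theorem, a fixed fraction of the domain can be made piecewise constant without leaving $\mathcal O$. Repeat on the remainder and pass to the limit.
\end{proof}

Two states are \emph{connected} if, for some $\nu\in\R^3$,
\begin{equation}\label{conn}
z_1-z_0=(a_1\nu,a_2\nu,C_1,C_2),\qquad C_1,C_2\perp\nu,\qquad\nu\cdot(p_0\times q_0)\ne0 .
\end{equation}
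This is the wave cone of \cite{GKY26,LY26} with a transversality condition. On the line through two connected states, $p\times q$ and the scalar products of $A,B$ with $p,q$ are affine.

\begin{lemma}\label{lam}
Let $z_0,z_1\in\M_\eta$ be connected and $0<t<1$. Then $z=(1-t)z_0+tz_1$ can be replaced by a piecewise constant field whose values are either equal to $z_0$ or arbitrarily close to $z_1$.
\end{lemma}

\begin{proof}
Write $C_i=\nu\times b_i$ and $z(\xi)=z+(a_1\xi,a_2\xi,\xi\times b_1,\xi\times b_2)$. At $z(\xi)$ we have
\[
B\cdot p-\eta A\cdot q=\xi\cdot V,\qquad V=b_2\times p+a_1B-\eta(b_1\times q+a_2A),
\]
where $V$ is evaluated at $z$. Here $V\perp\nu$. Adding multiples of $\nu$ to $b_1,b_2$ changes $V$ by any combination of $\nu\times p$ and $\nu\times q$. These vectors span $\nu^\perp$, so we may assume $V=0$. Then $z(\nabla h)$ is a field for every Lipschitz $h$.

Let $\xi_0=-t\nu$. Choose $\xi_1,\xi_2,\xi_3$ near $(1-t)\nu$ so that $0$ is interior to the convex hull of the four vectors. The function $h=\max\{0,\min_i(1+\xi_i\cdot x)\}$ gives the required replacement on a tetrahedron.
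\end{proof}

\subsection{Profiles}
For a state with $B\cdot q>0$ and $p\times q\ne0$ define
\[
\Delta=\frac1{B\cdot q},\qquad\rho=\Delta\,A\cdot p,\qquad X=\Delta\,(B,\ p\times q)\in\R^{3\times2},\qquad G=X^TX .
\]
We call $(G,\rho,\Delta)$ its \emph{profile}, and write $\|G\|$ for the largest eigenvalue of $G$. On $\M_0$ we have
\begin{equation}\label{recover}
p=(Xe_1\times Xe_2)/\Delta,\qquad B=Xe_1/\Delta,\qquad X^Tq=e_1 .
\end{equation}
Hence any $(X,\rho,\Delta)$, with $X$ of rank two and $\Delta>0$, comes from a state in $\M_0$. This state is unique up to adding a multiple of $p$ to $q$ and a vector of $p^\perp$ to $A$.

Let $q^T$ be the component of $q$ orthogonal to $p$. By \eqref{K}, the profiles of states in $\K_{\eps,0}$ are given by
\begin{equation}\label{exactprofile}
G=\rho\Id-\eps^2e_1\otimes e_1,\qquad\rho=|q^T|^{-2}+\eps^2,
\end{equation}
and all $\rho>\eps^2$ and $\Delta>0$ occur.

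\begin{definition}
We write $z\prec\bar z$ if the profiles of $z$ and $\bar z$ satisfy, for some $\ell$,
\begin{equation}\label{prec}
4\|G\|+1<\ell<\min\{\rho,\|\bar G\|\},\qquad
\rho-\ell<\min\{\tfrac12,\Delta/\bar\Delta\}\,(\bar\rho-\ell).
\end{equation}
This is an open condition on $z\in\R^{12}$.
\end{definition}

\begin{theorem}\label{reduce}
Fix $0<\eps\le1$. Let $Y\subset\R^{12}$ be a bounded open neighborhood of $\bar z\in\M_0$, and suppose that $\bar G$ has a top eigenvector not orthogonal to $e_1$. Let $\CC$ be a compact set of states $z\prec\bar z$. Then, for all small $\eta>0$, each $z\in\CC\cap\M_\eta$ can be replaced by a piecewise constant field with values in $\K\cup\GG Y$, bounded independently of $z$.
\end{theorem}

\begin{proof}
Call $z\in\M_0$ \emph{reducible} if it has a neighborhood $\mathcal N$ in $\R^{12}$ such that the conclusion holds for $\mathcal N$ in place of $\CC$. Reducible states form an open subset of $\M_0$ containing $\bar z$. This set is invariant under rotations of $\R^3$ and under the maps \eqref{rot} with $\eta=0$. By compactness, it suffices to show that each $z\in\M_0$ with $z\prec\bar z$ is reducible.

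\emph{Step 1. Let $z_0,z_1\in\M_0$ be connected. If $z_1$ is reducible, and $z_0$ is reducible or lies in $\K_{\eps,0}$, then every $z$ in the open segment between them is reducible.}

Let $z'\in\M_\eta$ be near $z$, with $\eta$ small. Suppose first that $z_0$ is reducible. On the line through $z'$ with direction $z_1-z_0$, the affine function $B\cdot p-\eta A\cdot q$ has small slope. We make the slope zero by adding to $C_2$ a small multiple of the component of $p'$ orthogonal to $\nu$. Then $z'$ lies between connected states of $\M_\eta$ near $z_0$ and $z_1$, and Lemma \ref{lam} applies.

Now let $z_0\in\K_{\eps,0}$. At $\eta=0$, the function $(s_1,s_2)\mapsto W(p_0+s_1\nu,q_0+s_2\nu)$ is the length of
\[
(p_0,\eps\,p_0\times q_0)+s_1(\nu,\eps\,\nu\times q_0)+s_2(0,\eps\,p_0\times\nu).
\]
These three vectors are independent, so the Hessian of this function is positive definite. By the implicit function theorem, some $z_0'\in\K_{\eps,\eta}$ near $z_0$ is connected to $z'$ with the same $\nu$. The line through them lies in $\M_\eta$ and passes near $z_1$. Lemma \ref{lam} applies again.

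\emph{Step 2. Reducibility depends only on the profile.}

Let $z$ be reducible, and let $\xi\perp p$ with $\xi\cdot q\ne0$. For small $\delta>0$ and $d=-1/(\eps^2\delta)$, the states $R_{\pm d}(p,q,A,B\pm\delta\xi)$ are reducible. They equal
\[
(p,q,A+\xi,B)\pm(0,\ dp,\ -\eps^2dB,\ \delta\xi).
\]
In the second term, replace $p$ by $\nu=p+s\,p\times\xi$, and $B$ by its projection on $\nu^\perp$. For small $s\ne0$ the new states lie in $\M_0$, are reducible, and are connected, since $\nu\cdot(p\times q)=s|p|^2\xi\cdot q$. Thus $(p,q,A+\xi,B)$ is reducible.

Such vectors $\xi$ generate $p^\perp$. Using $R_d$, we can then also add multiples of $p$ to $q$. Finally, $G$ determines $X$ up to a rotation.

\emph{Step 3. If the profile $(G',\rho,\Delta)$ is reducible and $0<G<G'$, so is $(G,\rho,\Delta)$.}

This is a corrugation in the manner of Nash \cite{Na54}. Let $z$ have the latter profile, let $\mathbf n=p/|p|$, and let $\nu\perp p$. The states $(\Id\pm\mathbf n\otimes\nu)_*z$ have midpoint $z$ and profile $(G+\xi\otimes\xi,\rho,\Delta)$, where $\xi=X^T\nu$. They are connected if $\xi_2\ne0$. The matrix $G'-G$ is a sum of two such terms $\xi\otimes\xi$, so Step 1 gives the claim.

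\emph{Step 4. Conclusion.}

Let $z\prec\bar z$, and put
\[
\theta=\frac{\rho-\ell}{\bar\rho-\ell}\in(0,\tfrac12),\qquad\Delta_0=\frac{\Delta-\theta\bar\Delta}{1-\theta}>0.
\]
Choose $z_0\in\K_{\eps,0}$ with data $(X_0,\ell,\Delta_0)$. Let $(\mathbf a,\mathbf b)$ be a positively oriented orthonormal eigenbasis of $\bar G$, where $\mathbf a$ is a top eigenvector and $\mathbf a_1\ne0$. Define $X_1$ by
\[
X_1\mathbf a=X_0\mathbf a=:e,\qquad X_1\mathbf b=\delta p_0 .
\]
For small $\delta>0$ we have $X_1^TX_1<\bar G$. Hence every $z_1\in\M_0$ with data $(X_1,\bar\rho,\bar\Delta)$ is reducible.

By \eqref{recover}, $p_0$ and $p_1$ span $e^\perp$, and
\[
q_0\cdot e=q_1\cdot e=\mathbf a_1,\qquad B_0\cdot p_1+B_1\cdot p_0=0 .
\]
Let $\nu=p_1-p_0$. Then $B_1-B_0\perp\nu$ and $\nu\cdot(p_0\times q_0)\ne0$. The freedom in $q_1$ and $A_1$ lets us arrange that $q_1-q_0\parallel\nu$ and $A_1-A_0\perp\nu$. So $z_0$ and $z_1$ are connected.

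Since $X/\Delta$, $\rho/\Delta$ and $1/\Delta$ are affine on the segment, it contains a state with data $((1-\theta)X_0+\theta X_1,\rho,\Delta)$. This state is reducible by Step 1. By \eqref{exactprofile}, its matrix $G'$ satisfies $G'\ge(1-\theta)^2(\ell-1)\Id>G$. Step 3 completes the proof.
\end{proof}

\section{Building Blocks of High Genus}\label{s3}

\subsection{Model data and circuits}
Fix an even function $I\in C_0^\infty(-1,1)$ with $I\ge0$ and $\sum_{n\in\mathbb Z}I(t-n)=1$. Fix a smooth nondecreasing $\sigma$ with $\sigma=0$ on $(-\infty,-1]$ and $\sigma=1$ on $[1,\infty)$. Constants depending only on $I$ and $\sigma$ are called \emph{absolute}. Let $h_D$ be one of the five functions
\begin{equation}\label{hD}
h_D(s,t)=I(t)\sigma(s)+\sum_{l=1}^{j}\ \sum_{n\equiv-l\ (\mathrm{mod}\,5)}I(t-n),\qquad0\le j\le4 .
\end{equation}
We treat two cases in parallel:
\[
\begin{array}{lllll}
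\text{Case I:}&0<T\le1,&(s,t)=(x_1/T,x_2),&c=c_0,&\kappa=0;\\
\text{Case II:}&T=1,&(s,t)=(x_2,x_1),&c=0,&\kappa>0.
\end{array}
\]
Here $c_0\le1/(4\|I'\|_\infty)$ is a positive absolute constant, fixed in Lemma \ref{leaf}. Case I will serve to reduce $\|G\|$, and Case II to reduce $\rho$. Put
\[
D=[-2T,2T]\times[-2,2],\quad D'=\tfrac34D,\quad D''=\tfrac58D,\quad F_D=x_1+i(x_2+c\,h_D).
\]
The map $F_D\colon\R^2\to\mathbb C$ is a diffeomorphism. For $\pm x_1\ge T$ it equals $x_1+iw_\pm(x_2)$, where $\frac12\le w_\pm'\le\frac32$ and $w_+-w_-=cI$.

\begin{definition}
A \emph{circuit} on an oriented surface is a closed complex $1$-form $\omega$ with exact real part, which is smooth and satisfies $\re\omega\wedge\im\omega>0$ outside a finite set. Near each exceptional point we require, in a positively oriented coordinate $\zeta$,
\[
\omega=d\Phi(\zeta^2)\ \ (\text{a \emph{zero}})\qquad\text{or}\qquad\omega=d\Phi(\zeta^2/|\zeta|)\ \ (\text{a \emph{winding point}}),
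\]
where $\Phi$ is an orientation-preserving local diffeomorphism. In a smooth family, $\Phi$ and $\zeta$ depend smoothly on the parameter. The \emph{stretch} of $\omega$ on a surface in $\R^3$ is the supremum of $|\xi|/|\omega(\xi)|$ over tangent vectors $\xi$.
\end{definition}

A radial homeomorphism that equals $\zeta/|\zeta|^{1/2}$ near $0$, and the identity outside a small disc, turns a zero into a winding point. The stretch is finite near a winding point.

\subsection{A surface of high genus}
In Case I, the stretch of $dF_D$ on the plane has order $1/T$. The next lemma makes it bounded, except on flat discs where the form is holomorphic.

\begin{lemma}\label{leaf}
If $c_0$ is small enough, there is a smooth connected embedded surface $S$ that equals $\{x_3=0\}$ outside a compact subset of $\operatorname{int}D''\times(-T/4,T/4)$ and has the following properties. It contains finitely many disjoint horizontal discs with conformal coordinates $|\zeta|\le r_2$. For some $r_1<r_2$, let $E$ be the union of the discs $|\zeta|\le r_1$. There is a smooth family of closed forms $\omega^a$, $0\le a\le1$, with $\re\omega^a=dv^a$, such that
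\begin{itemize}
\item[(a)] $\omega^a$ is holomorphic for $|\zeta|\le r_2$ and does not vanish for $r_1\le|\zeta|\le r_2$; on $S\setminus E$ it is a circuit with only winding points; outside $D''$ we have $\omega^a=dF_D$ and $v^a=x_1$;
\item[(b)] the stretch of $\omega^1$ on $S\setminus E$ is bounded by an absolute constant;
\item[(c)] $\int_Ev^1=0$, and the area $|E|$ can be made arbitrarily large;
\item[(d)] on each disc, $\omega^0=d\Phi(\zeta^k)$ with $\Phi$ holomorphic and injective.
\end{itemize}
Here $S$ is oriented by the normal that equals $e_3$ far away.
\end{lemma}

\begin{proof}
We attach a stack of $N$ flattened spheres to the plane by many thin tubes.

\emph{Step 1. Sinks and sources.}
In this step $z\in\mathbb C$. Extend $-dz/(2\pi z)$ from $0<|z|\le1$ to a closed form supported in the half-strip $\{\re z>-2,\ |\im z|<2\}$. We do this so that its real part has a primitive of bounded support, and so that for $\re z\ge2$ it equals $-ib(\im z)\,d\im z$, where $b\ge0$ and $\int b=1$. Let $\varpi$ be its pull-back by $z\mapsto z/R_0$. For a large absolute $R_0$ we have $|\varpi|\le\frac14$ on $|z|\ge R_0$. Thus $dz+\varpi$ is a circuit on $\mathbb C\setminus\{0\}$ with one zero, at $1/(2\pi)$. Turn this zero into a winding point. The stretch is then bounded.

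Scaling both the plane and the form by $\mathsf s>0$ gives a \emph{sink of strength} $\mathsf s$, with the same stretch. It differs from $dz$ only in a half-strip of width $4R_0\mathsf s$, its \emph{wake}. The integral of its imaginary part across the wake is reduced by $\mathsf s$. A \emph{source} is obtained by changing the signs of both $z$ and the form.

\emph{Step 2. The spheres.}
Let $f=f_1+if_2$ map the closed unit disc conformally onto the ellipse $\{4x_1^2/T^2+x_2^2\le1\}$. Let $c_1$ be a small absolute constant, fixed in Step 3. There are real trigonometric polynomials $\mu,\nu$ on the circle $\zeta=e^{i\vartheta}$ with $\int\nu=0$ and
\begin{equation}\label{munu}
c_1|f'|\le\mu\le2c_1|f'|,\qquad|\nu|\le\frac\mu2,\qquad\Big|\int_{\{f_2<x_2\}}\nu\,d\vartheta-cI(x_2)\Big|\le T\quad\forall x_2 .
\end{equation}
Indeed, approximate $\frac c2I'(f_2)|\partial_\vartheta f_2|$ uniformly, and take $c_0\|I'\|_\infty<c_1$.

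We choose $N$ large, and then $k$ large. The symbols $O$ and $o$ refer to $k\to\infty$. Put $\mu_j=\mu+j\nu/N$, $\vartheta_l=\pi l/k$ and $\zeta_l=e^{i\vartheta_l}$. For $1\le j\le N$ define, on the Riemann sphere,
\[
\omega_j=\frac1k\sum_{l=1}^{2k}\frac{m_{jl}\,d\zeta}{\zeta-\zeta_l},\qquad
m_{jl}=\begin{cases}\mu_{j-1}(\vartheta_l),&l-j\text{ odd},\\-\mu_j(\vartheta_l),&l-j\text{ even}.\end{cases}
\]
The poles are sources ($m_{jl}>0$) and sinks ($m_{jl}<0$) of strength $2\pi|m_{jl}|/k$. Each kind has total strength $\int\mu$, so $\omega_j$ is regular at infinity. The sinks of $\omega_j$ have the same positions and strengths as the sources of $\omega_{j+1}$.

Comparing poles and the limits as $\im\vartheta\to\pm\infty$, we find
\begin{equation}\label{rim}
\omega_j=\Big[(-1)^{j-1}\frac{\mu_{j-1}+\mu_j}{2\sin k\vartheta}-\frac{\nu\cot k\vartheta+\tilde\nu}{2N}\Big]d\vartheta ,
\end{equation}
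where $\tilde\nu$ is the conjugate polynomial of $\nu$. On the band $|\im\vartheta|\le1/k$ we have $|\sin k\vartheta|,|\cos k\vartheta|\le2$. Hence, for $N$ and $k$ large,
\begin{equation}\label{rimbound}
|\omega_j|\ge\tfrac18\mu(\re\vartheta)\,|d\vartheta|\qquad\text{on this band.}
\end{equation}

Put $r_1=e^{-1/k}$ and $r_2=e^{-1/(2k)}$. Embed the $j$th sphere, at height $jT/(8N)$, as a pillow of thickness $O(1/k)$. Its horizontal upper face is $f(\zeta)$, $|\zeta|\le r_2$. Its horizontal lower face is $f(1/\bar\zeta)$, $|\zeta|\ge1/r_2$, where we use the coordinate $1/\zeta$. The remaining band is folded with a smooth U-shaped cross-section, with differential bounded by $2|f'|$. These faces are the discs of the lemma. By \eqref{munu} and \eqref{rimbound}, the stretch outside $E$ is at most $C/c_1$.

The primitive $v_j=k^{-1}\sum_lm_{jl}\log|\zeta-\zeta_l|$ of $\re\omega_j$ is a Riemann sum. Uniformly at distance at least $k^{-3}$ from the poles,
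\begin{equation}\label{pot}
v_j=-\frac1{2\pi N}\int\nu(\vartheta)\log|\zeta-e^{i\vartheta}|\,d\vartheta+o(1).
\end{equation}
The main term does not depend on $j$, and it is less than $T/100$ in modulus for large $N$. On the $j$th pillow set $v^1=v_j+t_0+jT/(4N)$, with $t_0$ chosen so that $\int_Ev^1=0$. Then $|v^1|\le T/4$ wherever \eqref{pot} applies. Since $|E|\ge NT$, we have (c).

\emph{Step 3. The plane.}
Divide $[-1,1]$ into intervals of length between $T$ and $2T$. The part of the boundary of the ellipse on which $x_2$ lies in one such interval has length at most $CT$. So the sources of $\omega_1$ on it have total strength at most $Cc_1T$.

On $\{x_1\le-T/2\}$ use the coordinate $x_1+iw_-(x_2)$. For each source of $\omega_1$, put a sink of equal strength on the line $x_1=-T$, in the same interval. If $c_1$ is small, the wakes fit disjointly in these intervals. In the same way, on $\{x_1\ge T/2\}$ use $w_+$ and put sources on the line $x_1=T$ to match the sinks of $\omega_N$.

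Near $x_1=\pm T/2$ the resulting forms are $d(x_1+i\tilde w_\pm(x_2))$, where $\tilde w_\pm$ is $w_\pm$ minus the accumulated strengths of the wakes. We have $\frac14\le\tilde w_\pm'\le2$, and $\tilde w_+=\tilde w_-$ for $|x_2|\ge1$. The last inequality in \eqref{munu} gives
\[
|\tilde w_+-\tilde w_-|\le CT
\]
with $C$ absolute. On $|x_1|\le T/2$ use the form $d\big(x_1+i[\tilde w_-+\sigma(2x_1/T)(\tilde w_+-\tilde w_-)]\big)$. Its stretch is bounded by an absolute constant.

\emph{Step 4. The tubes.}
Every sink is now paired with a source of the same strength $\mathsf s$, which is comparable to $1/k$. Near each pole the form is $\pm\mathsf s\,d\zeta'/(2\pi\zeta')$ in a suitable holomorphic coordinate. Remove a disc of radius about $k^{-2}$ bounded by a level curve of $v^1$.

Join the two circles of a pair by a cylinder $[0,\ell]\times(\R/\mathsf s\mathbb Z)$, carrying the differential of its complex coordinate. Here $\ell$ is the value of $v^1$ on the source circle minus its value on the sink circle. By \eqref{pot}, $\ell=T/(4N)+o(1)$ between consecutive pillows, and $\ell\ge T/2$ between a pillow and the plane. Thus $\omega^1$ and $v^1$ extend smoothly over the cylinders.

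Join the paired poles by disjoint smooth arcs, lying above the plane and outside the pillows and meeting them orthogonally. They can be chosen of length at most $CT/N$ and $CT$, respectively, hence at most $C\ell$. Embed each cylinder as follows. Its first third covers the first removed disc, except for a tiny hole. Its middle third is a very thin tube around the arc. Its last third covers the other disc, except for a tiny hole. Round off the two corners. The circles of the cylinder are traversed with speed $O(k^{-2})/\mathsf s=o(1)$, and its generators with speed at most $C$. This defines $S$ and proves (b).

\emph{Step 5. The deformation.}
Replace $\mu_j$ by $a\mu_j+\frac12(1-a)\min\mu$. The strengths do not increase, so the wakes remain disjoint. Formula \eqref{rim} still excludes zeros on the bands, and all cylinders still have positive length. The construction therefore gives a smooth family of surfaces and forms. Identify these surfaces with $S$ by diffeomorphisms that are the identity away from the tubes. This gives (a). For $a=0$, the form \eqref{rim} is a multiple of $\zeta^{k-1}d\zeta/(1-\zeta^{2k})$. So (d) holds with $\Phi$ a multiple of $\operatorname{artanh}$.
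\end{proof}

\subsection{Completion to a foliation}
Next we remove the handles by passing through a family of level sets. No quantitative estimate is needed here.

\begin{definition}
A \emph{branched foliation} is a triple $(u,\omega,\Gamma)$ with the following properties.
\begin{itemize}
\item $u$ is Lipschitz, and $\Gamma$ is a closed set meeting each level set of $u$ in finitely many points. Off $\Gamma$, $u$ is a smooth submersion with connected level sets, the \emph{leaves}, which we orient by $\nabla u$.
\item Off $\Gamma$, $\omega$ is a smooth closed complex $1$-form along the leaves, with $\re\omega\wedge\im\omega>0$.
\item Along the leaves, $\re\omega=dv$ everywhere and $\im\omega=dw$ near $\Gamma$, where $v,w$ are Lipschitz and smooth off $\Gamma$.
\item $|\nabla u|$ and $|\omega(\xi)|/|\xi|$ are bounded above and away from zero.
\end{itemize}
\end{definition}

\begin{lemma}\label{complete}
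Let $S$ be as in Lemma \ref{leaf}. Let $\omega_S$ be a circuit on $S$ with only winding points, equal to $dF_D$ outside $D''$. Then there is a branched foliation of $\R^3$ such that
\begin{itemize}
\item[(a)] near $S$, $u$ is the signed distance to $S$, and $\omega$ is the pull-back of $\omega_S$ by the nearest-point projection;
\item[(b)] $u=x_3$, $v=x_1$ and $\omega=dF_D$ outside a compact subset of $\operatorname{int}D'\times(-T/3,T/3)$.
\end{itemize}
\end{lemma}

\begin{proof}
We treat the side above $S$; the other is the same. Turn the winding points of $\omega_S$ into zeros. Until Step 5, all circuits have only zeros and equal $dF_D$ near infinity.

\emph{Step 1. The function.}
Extend the distance function to a Morse function $u$ that equals $x_3$ outside a compact subset of $\operatorname{int}D''\times(-T/3,T/3)$. The region between $S$ and $\{x_3=T/3\}$ is connected. So we may assume that all critical points have index $1$ or $2$, that their values are distinct, and that those of index $1$ come first \cite[\S\S4, 8]{Mi65}. Viewed from below or from above, each level set arises from a connected surface by attaching handles. Hence every level set is connected, even after its critical point is removed.

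\emph{Step 2. Circuits on a fixed surface.}
Consider a connected oriented surface that coincides with the plane outside a compact set. A metric equal to $|dF_D|^2$ near infinity makes it a compact Riemann surface with one puncture. There is a unique meromorphic differential with purely imaginary periods whose only pole is at the puncture, with principal part $dF_D$ \cite[Ch.~II--III]{FK92}. It depends smoothly on the metric. Near infinity it is $d(F_D+O(1/F_D))$, so we can cut it off to $dF_D$ far away.

Multiple zeros can be removed, also in one-parameter families. Indeed, near such a zero add $d(\phi\,(b_1\zeta+b_2\zeta^2))$, where $\zeta$ is a holomorphic coordinate, $\phi$ is a cutoff that is locally constant on the surface near the zeros, and $b_1,b_2\in\mathbb C$ are small. A multiple zero imposes four real conditions on three variables, so by Sard's theorem none remains for a generic choice.

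Thus circuits exist. Moreover, any two are joined by a smooth path. To see this, first deform each $\Phi$ near $0$ so that it is conformal there. Each circuit is then the differential associated with some metric, and we interpolate the two metrics linearly.

\emph{Step 3. Critical levels.}
Near a critical point there are coordinates $(t,\zeta)\in\R\times\mathbb C$ in which $u=\text{const}\pm(t^2+\re\zeta^2)$. Set
\begin{equation}\label{node}
F=t\pm i\im\zeta^2,
\end{equation}
with the sign for which the Jacobian of $(u,F)$ is nonnegative. This Jacobian is comparable to $|\zeta|^2$.

Locally the critical level is a double cone. The map $F$ sends each of its halves homeomorphically onto a neighborhood of $0$, and is a diffeomorphism away from the vertex. Separate the halves and use $F$ as a chart on each. We obtain a connected oriented surface with two marked points.

Take any circuit on this surface, and two regular points of it at which the primitive of the real part has the same value. Pulling back by a compactly supported diffeomorphism, we move these points to the marked points and make the circuit equal to $dF$ near both. Its real part is then exact on the critical level itself. Transport the circuit to nearby levels by a flow away from the critical point, and use $dF$ near the critical point. On the two annuli where these definitions overlap, their primitives are $C^1$-close, and we glue them with a cutoff.

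By Step 2 we can now join $\omega_S$, these local families, and finally $dF_D$. We obtain a smooth form on all the levels, equal to $dF_D$ outside a compact set.

\emph{Step 4. Localization.}
Normalize $F_D(0)=0$. Let $D_1$ be a rectangle homothetic to $D$ and strictly between $D''$ and $D'$; then $F_D(D_1)$ is a rectangle. Take the radial vector field of the coordinate $F_D$, and cut it off inside $D_1$ so that it vanishes near $D''$. Its flow $\Psi_\lambda$, $\lambda\ge0$, preserves $u$ and satisfies $F_D\circ\Psi_\lambda=e^\lambda F_D$ outside $D_1$. For large $\lambda$, the form $e^{-\lambda}\Psi_\lambda^*\omega$ equals $dF_D$ outside $D_1$. We let $\lambda$ rise from $0$ to this value on initial levels where $\omega=\omega_S$, and return to $0$ on final levels where $\omega=dF_D$.

\emph{Step 5. Winding.}
The zeros and critical points form a smooth compact curve $\Gamma$. Near $\Gamma$, let $w$ be the primitive of $\im\omega$ that vanishes on $\Gamma$; at critical points it is given by \eqref{node}. Along $\Gamma$ the differential of $(u,v,w)$ has rank one, with kernel transverse to $\Gamma$. The Jacobian is comparable to the square of the distance to $\Gamma$.

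Take a tubular neighborhood whose fibers are tangent to these kernels. In its coordinates $(t,\zeta)$, the map $(u,v,w)$ has no term linear in $\zeta$. Compose with a homeomorphism that is radial in the fibers, equals $\zeta/|\zeta|^{1/2}$ near $\Gamma$, and is the identity outside the tube. The composition is Lipschitz, with Jacobian bounded away from zero. Near $S$ we choose this homeomorphism to restore the original winding points.
\end{proof}

\subsection{The cell}
For Lipschitz functions $v,w,\chi$ put
\begin{equation}\label{clebsch}
Z[v,w,\chi]=(e_3,\ \nabla v,\ \nabla v\times\nabla\chi,\ \nabla w\times e_3).
\end{equation}
This is a field for every $\eta$, because $A\cdot q=B\cdot p=0$.

Let $0<\tau<T/10$, $H=T-\tau$ and $Q=D\times[-H,H]$. A \emph{background} on $Q$ is a field \eqref{clebsch} with
\begin{equation}\label{bg}
v+iw=\lambda F_D+F_0,\qquad\chi=\beta w+\kappa h_D/\lambda+\chi_0 .
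\end{equation}
Here $\beta\in[\beta_0,3\beta_0]$ is a constant, and $\lambda,F_0,\chi_0$ are smooth functions of $x_3$ with
\[
\lambda\ge1,\qquad\lambda\ge\lambda_0\ \text{ for }|x_3|\ge H-\tau .
\]
A family of backgrounds is \emph{bounded} if $\lambda,F_0',\chi_0'$ are bounded in every $C^l$. The open set of \emph{good} states is
\[
\mathcal G=\{z:\ B\cdot q>0,\ \ p\times q\ne0,\ \ \|G\|<C_0,\ \ \beta_0/2<\rho<C_0\beta_0\}.
\]

\begin{theorem}\label{cell}
Let $C_0$ be a large absolute constant. In Case I, let $T$ be arbitrary and $\beta_0$ sufficiently large. In Case II, let $\beta_0=12C_0$ and $\kappa=|E|$, with $E$ from Lemma \ref{leaf}. Let $\lambda_0$ be sufficiently large, independently of $\tau$.

Then, for every $\tau$ and every bounded family of backgrounds, there are a compact set $\CC\subset\mathcal G$ and a compact set $\E\subset\operatorname{int}Q$, with $|\E|>0=|\partial\E|$, for which the following holds. For all small $\eps,\eta>0$, each background of the family can be replaced on $\operatorname{int}Q$ by a piecewise smooth field with values in $\K$ on $\E$ and in $\CC$ elsewhere. These fields are uniformly bounded.
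\end{theorem}

\begin{proof}
We write $y$ for the value of $u$. The symbol $o(1)$ refers to $\eps,\eta\to0$ and is uniform over the family.

\emph{Step 1. The leaves.}
We first define forms $\omega_y$ on $S$ and a radius $r(y)$. For $|y|\le H-\tau$, let $\omega_y=\omega^1$ and $r=r_1$. As $|y|$ increases from $H-\tau$ to $H-\tau/2$, we make three deformations, with pauses before and after each. On the discs, write $\zeta=\varrho e^{i\vartheta}$.
\begin{itemize}
\item[(i)] Deform $\omega^1$ to $\omega^0$, keeping $r=r_1$.
\item[(ii)] Let $r$ decrease to $0$, affinely near the point where it vanishes. Fix a smooth $b$ with $b'>0$, such that $b(\varrho)=\varrho$ near $0$ and $b(\varrho)=\varrho^k$ for $\varrho\ge r_1$. Let $\omega_y$ have the primitive
\[
\Phi\big(b(r)(\zeta/r)^k\big)\ \text{ for }\varrho\le r,\qquad\Phi\big(b(\varrho)e^{ik\vartheta}\big)\ \text{ for }\varrho\ge r .
\]
\item[(iii)] Keep $r=0$ and split the singular point. Let $V\colon\mathbb C\to\mathbb C$ equal $\varrho e^{ik\vartheta}$ for $\varrho\ge1$, with $dV$ a circuit having only winding points. To obtain $V$, perturb $\zeta^k$ near $0$ by a small linear term and compose with radial maps. Near $\zeta=0$ use the primitive $\Phi(tV(\zeta/t))$, where $t$ increases from $0$, at first affinely in $y$, to a small value.
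\end{itemize}

Apply Lemma \ref{complete} to the final circuit, and call the resulting function $u_0$. Let $d>0$ be so small that (a) of that lemma holds for $|u_0|\le d$, and that the parallel surfaces there are $2$-bi-Lipschitz to $S$. Let $\psi$ be an increasing diffeomorphism of $[-H,H]$ that is the identity near the ends and maps $[-d,d]$ linearly onto $[-H+\tau/2,H-\tau/2]$. Over $D'$ put $u=\psi(u_0)$. Over $D\setminus D'$ let $\{u=y\}$ be the graph
\[
x_3=\phi\,\psi^{-1}(y)+(1-\phi)\,y,
\]
where $\phi(x_1,x_2)\in[0,1]$ equals $1$ near $D'$ and $0$ near $\partial D$, and $|\nabla\phi|\le C/T$. These graphs have absolutely bounded slope.

Let $\omega_0$ be the following form along the leaves. Over $D'$ it is $\omega_y$ for $|y|\le H-\tau/2$, and the form of Lemma \ref{complete} on the other leaves. Over $D\setminus D'$ it is $dF_D$. Let $v_0$ be the primitive of its real part. It has no local extrema on the leaves, so
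\begin{equation}\label{range}
|v_0|\le\tfrac32T\qquad\text{over }D'.
\end{equation}

Let $\E$ be the closure of the set $\{\varrho<r(y)\}$. It consists of finitely many spindles, each with two conical tips. In each spindle $u$ is an affine function of $x_3$, and $\omega_0$ is holomorphic on the horizontal slices. Outside $\E$ we have a branched foliation, with singular set $\Gamma$. The form $\im\omega_0$ has a Lipschitz primitive along the leaves near $\E\cup\Gamma$: two local choices differ by a function of $y$, and can be interpolated along the arcs of $\Gamma$.

Set $\omega=\lambda(u)\omega_0$ and $v=\lambda(u)v_0+\re F_0(u)$, and let $w$ denote local primitives of $\im\omega$. The vector field $B_0=\nabla w\times\nabla u$ is well defined, bounded and divergence-free. For a state $(\nabla u,\nabla v,A,B_0)$, the matrix $X$ is the inverse of $\omega$, and
\begin{equation}\label{rhoflux}
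\text{the flux form of $A$ through the leaf is }\ \rho\,dv\wedge dw .
\end{equation}
Off $\E$, the stretch of $\omega_0$ is absolutely bounded for $|y|\le H-\tau$. On the other leaves it is bounded independently of $\tau$. So for large $\lambda_0$ we have $\|G\|\le C_0/2$ off $\E$.

\emph{Step 2. The exact solution in $\E$.}
Over a spindle, the graph of $(\eta^{-1/2}u,\eps\tilde v)$ lies in a hyperplane. It is therefore minimal if $\eps\tilde v$ solves the scalar minimal surface equation in the variables $(x_1,x_2,y/\gamma)$, where $\gamma=(\eta^{-1}+|\nabla u|^{-2})^{-1/2}$.

Put $\hat\zeta=\zeta/r$ and $t=\int dy/r$. The spindle becomes the cylinder $\{|\hat\zeta|\le1\}\times\R$. Call a function \emph{tame} if it is uniformly bounded together with each of its derivatives in $(\hat\zeta,t)$. By Step 1, $v$ is a smooth function of $y$ plus $r$ times a tame function, and it is harmonic on each slice.

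We seek $\tilde v=v+r\varphi$ with $\varphi=0$ for $|\hat\zeta|=1$. Substitute $t=t_0+\gamma t'$ and multiply the equation by $r$. It becomes
\begin{equation}\label{pde}
|f'|^{-2}\Delta_{\hat\zeta}\varphi+\partial_{t'}^2\varphi=\gamma\,\mathcal N_1+\eps^2\mathcal N_2 .
\end{equation}
Here $|f'|$ is the conformal factor of the coordinate $\zeta$. The $\mathcal N_i$ are polynomials, with tame coefficients, in $\varphi$ and its first two derivatives in $(\hat\zeta,t')$.

By the maximum principle, with the barrier $1-|\hat\zeta|^2$, and by the Schauder estimates \cite[Ch.~6]{GT01}, the left side has a uniformly bounded Dirichlet inverse $C^{0,1/2}\to C^{2,1/2}$. The contraction principle gives a unique small solution, of size $O(\gamma+\eps^2)$. The same bound holds for its higher derivatives.

The equation depends smoothly on $t_0$, with uniform bounds. So all $t_0$-derivatives of the solution are also $O(\gamma+\eps^2)$. By uniqueness, changing $t_0$ only translates the solution, and these derivatives are derivatives in $t$. Thus $\varphi=o(1)$ with all derivatives in $(\hat\zeta,t)$.

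Let $A_e,B_e$ be given by \eqref{K} for $(\nabla u,\nabla\tilde v)$. They are divergence-free in the interior of $\E$, and in the same sense
\begin{equation}\label{Ae}
A_e=\nabla u/|\nabla u|+o(1),\qquad B_e=B_0+o(1).
\end{equation}
Put $\tilde v=v$ outside $\E$. It remains to extend $A_e$ and $B_e$.

\emph{Step 3. The fluxes near $\E\cup\Gamma$.}
Outside a spindle use the coordinates $(y,\varrho,\vartheta)$. In them $v$ and $w$ are smooth, also near the tips. We describe a vector field by its three components multiplied by the volume density, which is comparable to $\varrho$. For $\varrho>r(y)>0$ set
\begin{align*}
A&=\beta\,\nabla v\times\nabla w+(0,\ \mathsf a,\ 0),\\
B&=B_0+\Big(\eta\,\mathsf a\,\partial_\varrho v,\ \ \mathsf b-\eta\int_{r(y)}^\varrho\partial_y(\mathsf a\,\partial_\varrho v)\,d\varrho,\ \ 0\Big).
\end{align*}
The functions $\mathsf a,\mathsf b$ of $(y,\vartheta)$ are determined by requiring that the normal components on $\partial\E$ agree with those of $A_e,B_e$. Beyond the tips and along the rest of $\Gamma$, keep only the first term in each formula.

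The functions $\mathsf a/r$ and $\mathsf b/r$ are tame. By \eqref{Ae}, and since $B_0$ is divergence-free across $\partial\E$, we have $\mathsf b/r=o(1)$ with its derivatives. In particular $\mathsf a$ is Lipschitz and vanishes at the tips. Hence, near $\E\cup\Gamma$, the fields $A,B$ are bounded and divergence-free, $B-B_0=o(1)$, and
\begin{equation}\label{constraint}
B\cdot\nabla u=\eta\,A\cdot\nabla\tilde v .
\end{equation}

We extend these fields to $Q^\circ=\operatorname{int}Q\setminus(\E\cup\Gamma)$ with the help of the following fact.

\smallskip
\noindent$(*)$ \emph{Let $\phi$ be supported in a fixed compact subset of $Q^\circ$, with $\int_{\{u<y\}}\phi=0$ for all $y$. Then $\phi=\dv V$, where $V$ is tangent to the leaves and is supported in a fixed compact subset of $Q^\circ$.}
\smallskip

Indeed, the leaves in $Q^\circ$ are connected. After a partition of unity in $y$, we may work in the product of an interval and a connected piece of a leaf. There we apply the Poincar\'e lemma for compactly supported $2$-forms, with $y$ as a parameter. This fixed linear operator preserves smoothness on any range of levels, bounds on all derivatives along the leaves, and Lipschitz bounds in $y$ for those derivatives.

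\emph{Step 4. The field $A$.}
Let $\theta_\pm(x_1,x_2)\ge0$ be smooth, with integral $1$, bounded by $C/T$, and supported in $\operatorname{int}D\cap\{\pm x_1>\frac32T\}$. Let $e(y)\in[0,1]$ equal $1$ near $\pm H$, and be supported on levels where $u=x_3$ and $\omega_0=dF_D$. Outside $\E$ we prescribe the flux of $A$ through the leaves to be
\[
\Theta=\beta\,dv\wedge dw+\big(\kappa e\,\partial_2h_D+m_+\theta_++m_-\theta_-\big)\,dx_1\wedge dx_2 .
\]
We choose $m_\pm(y)$ so that
\begin{equation}\label{moments}
\begin{gathered}
\text{the fluxes of $A$ and $\tilde vA$ through $\{u=y\}$ equal}\\
\text{those of the background through $D\times\{y\}$.}
\end{gathered}
\end{equation}

By Stokes' theorem, the integrals of $dv\wedge dw$ and $v\,dv\wedge dw$ over a full leaf are the same as for the background. Let $E_y=\E\cap\{u=y\}$. By \eqref{Ae}, condition \eqref{moments} becomes, for $j=0,1$,
\begin{align*}
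\sum_\pm m_\pm\int x_1^j\theta_\pm={}&\beta\int_{E_y}v_0^j\,dv\wedge dw\\
&+\Big[\kappa(1-e)\int_Dx_1^j\,\partial_2h_D-\int_{E_y}v_0^j\Big]+o(1).
\end{align*}
We have $\int_{E_y}dv\wedge dw\le\lambda^2|F_D(D)|\le CT\lambda^2$. By \eqref{range}, the first term on the right therefore contributes an amount between $0$ and $C\beta T\lambda^2$ to each of $m_\pm$. The bracket contributes at most $C|E|$ in modulus.

In Case I we take $\beta_0\gg|E|/T$. In Case II the bracket vanishes for $|y|\le H-\tau$, by Lemma \ref{leaf}(c) and the evenness of $I$. On the other leaves $\lambda\ge\lambda_0$, and we take $\lambda_0^2\gg\kappa$. In both cases, since $dv\wedge dw\ge\frac12\lambda^2dx_1\wedge dx_2$ on the support of the added terms,
\begin{equation}\label{Theta}
\tfrac34\beta_0\,dv\wedge dw\le\Theta\le\tfrac12C_0\beta_0\,dv\wedge dw .
\end{equation}

With a fixed partition of unity, choose a vector field with flux form $\Theta$ that equals the field of Step 3 near $\E\cup\Gamma$ and the background near $\partial Q$. By \eqref{moments} its divergence satisfies the hypothesis of $(*)$. Subtracting $V$, we obtain a divergence-free $A$ with the same flux form.

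The fluxes through $E_y$ are, up to smooth factors, $r^2$ times tame functions. So $m_\pm$ are uniformly $C^{1,1}$. Hence $A$ is uniformly bounded, and is smooth in $Q^\circ$ except on the two levels of the tips. On compact subsets of $Q^\circ$, its derivatives along the leaves are uniformly Lipschitz.

\emph{Step 5. The field $B$.}
With a fixed partition of unity, glue
\[
B_0+\eta\,(A\cdot\nabla v)\,\nabla u/|\nabla u|^2
\]
to the field of Step 3, in a neighborhood of $\E\cup\Gamma$ where $A$ was not changed. The result satisfies \eqref{constraint} and equals the background near $\partial Q$. Its divergence is supported in a fixed compact subset of $Q^\circ$, and is $o(1)$ with all derivatives along the leaves.

By \eqref{constraint}, its flux through $\{u=y\}$ is the $y$-derivative of $\eta\int_{\{u<y\}}\dv(\tilde vA)$. By \eqref{moments} this integral has the same value as for the background, namely zero. So $(*)$ applies, and gives a divergence-free $B=B_0+o(1)$ satisfying \eqref{constraint}.

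The field $(\nabla u,\nabla\tilde v,A,B)$ equals the background near $\partial Q$ and lies in $\K$ on $\E$. Elsewhere, by Step 1, \eqref{rhoflux} and \eqref{Theta}, it lies within $o(1)$ of a fixed compact subset of $\mathcal G$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s4}

\subsection{Main stage theorem}
Let the parameters be as in Theorem \ref{cell}, and put
\[
J=\frac{c}{25T},\qquad\bar z_\beta=\Big(e_3,\ e_1,\ \big(\beta+\tfrac\kappa{25}\big)e_3,\ e_1-Je_2\Big).
\]
This is the field $Z[x_1,\,x_2+c\bar h,\,\beta(x_2+c\bar h)+\kappa\bar h]$ with $\bar h=s/25$. Its profile is
\begin{equation}\label{target}
\bar G=\begin{pmatrix}1+J^2&-J\\-J&1\end{pmatrix},\qquad\bar\rho=\beta+\frac\kappa{25},\qquad\bar\Delta=1 .
\end{equation}

\begin{theorem}\label{stage}
In each of the two cases there are an open ball $Y\subset\R^{12}$ centered at $\bar z_{2\beta_0}$, a compact set $\CC\subset\mathcal G$, and $c_*>0$, such that the following holds for all small $\eps,\eta>0$. Every $z\in Y\cap\M_\eta$ can be replaced on any bounded open set $O$ by a field, bounded independently of $z$ and $O$, for which
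\begin{itemize}
\item[(a)] $O$ is, up to a null set, a disjoint union of three open sets on which the field is smooth, with values in $\K$, $\GG\CC$ and $Y$, respectively;
\item[(b)] the first of these sets has measure at least $c_*|O|$.
\end{itemize}
\end{theorem}

\begin{proof}
We fill a large pyramid with cells. Each cell needs a large factor $\lambda$ near its top and bottom, and neighboring cells take turns in receiving it. Write $x=(x',y)$, and $\nabla'$ for the gradient in $x'$.

\emph{Step 1. Islands and windows.}
For $\alpha=(m,n)\in\mathbb Z^2$ with $m\equiv n\pmod5$, let $x^\alpha$ be the point with $(s,t)=(5m,n)$. The \emph{islands} $D^\alpha=x^\alpha+D$ are disjoint.

Fix $\lambda_0$ large and $\delta_0$ small, depending on $T$ and $\kappa$. For large $R$ there is a smooth $\Lambda\colon\R^2\to[1,\lambda_0]$ that is constant on each island and satisfies
\[
\Lambda=\lambda_0\text{ on }D,\qquad\Lambda=1\text{ for }|x'|\ge R/2,\qquad|x'||\nabla'\log\Lambda|\le\delta_0 .
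\]
To construct it, compose a logarithmic cutoff with a smooth map that commutes with the lattice translations and collapses each island to its center.

Choose phases $\theta_\alpha\in[0,1)$, periodic in $\alpha$, that are distinct whenever $0<|x^\alpha-x^{\alpha'}|\le2R$. Put $y_l^\alpha=2T(l+\theta_\alpha)$ for $l\in\mathbb Z$. Fix $\tau$ so small that the \emph{windows}
\[
\{|x'-x^\alpha|\le R,\ \ |y-y^\alpha_l|\le3\tau\}
\]
are pairwise disjoint.

\emph{Step 2. The pyramid.}
Let $M$ be a large integer. All bounds below are independent of $M$. We use the indices $\alpha$ with $1\le m\le M$ and $|n|\le5(M-m)$. For these we put $L_m=3(M-m)+1$, and use the windows with $|l|\le L_m$ and the \emph{cells}
\[
D^\alpha\times[y_l^\alpha+\tau,\ y^\alpha_{l+1}-\tau],\qquad-L_m\le l<L_m .
\]
The number of cells is comparable to $M^3$.

Let $a_\alpha(y)\in[0,1]$ equal $1$ on $[y^\alpha_{-L_m}+\tau,\,y^\alpha_{L_m}-\tau]$ and vanish at distance $2\tau$ or more from this interval, with uniformly bounded derivatives. Define
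\[
h=\sum_\alpha a_\alpha(y)\,I(t-n)\,\sigma(s-5m).
\]
Near the support of the $m$th row of this sum, and near its cells, each earlier row $m'$ equals $\sum_{n\equiv m'}I(t-n)$. Five consecutive rows of this kind add up to $1$. Consequently:
\begin{itemize}
\item all derivatives of $h$ of positive order are bounded, and $|\partial_th|\le2\|I'\|_\infty$;
\item on each cell, $h$ is a translate of one of the functions \eqref{hD}, plus a constant;
\item $|h-\bar h|\le C$ on the union $\Pi$ of the cells and windows.
\end{itemize}

\emph{Step 3. Magnification.}
In the window at $(x^\alpha,y^\alpha_l)$ put $\lambda=\Lambda(x'-x^\alpha)^{e(y-y_l^\alpha)}$. Here $e\in C_0^\infty(-3\tau,3\tau)$ has values in $[0,1]$ and equals $1$ on $[-2\tau,2\tau]$. For a function $\phi$ set
\[
\phi^{[\lambda]}(x',y)=\phi(x^\alpha,y)+\lambda\,\big(\phi(x',y)-\phi(x^\alpha,y)\big).
\]
Outside the windows put $\lambda=1$ and $\phi^{[\lambda]}=\phi$. Then
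\begin{equation}\label{mag}
|\nabla'\phi^{[\lambda]}-\lambda\nabla'\phi|\le\delta_0\lambda\|\nabla'\phi\|_\infty ,
\end{equation}
and the same holds with $1/\lambda$ in place of $\lambda$. Consider $Z[v,w,\chi]$ with
\[
v=x_1^{[\lambda]},\qquad w=(x_2+ch)^{[\lambda]},\qquad\chi=\beta w+\kappa\,h^{[1/\lambda]}.
\]
Its restrictions to the cells form bounded families of backgrounds \eqref{bg}, of five types.

At each point outside the cells, either $\partial_sh=0$ or $\lambda=\lambda_0$. The matrix $X$ is the inverse of $\nabla'(v,w)$. By \eqref{mag}, $\|G\|$ is therefore bounded there by an absolute constant, which we may assume is less than $C_0/2$. Also
\[
\rho=\beta+\kappa\lambda^{-2}\big(\partial_sh+O(\delta_0)\big)\in[\beta-1,\beta+1].
\]
So outside the cells the field lies in a fixed compact subset of $\mathcal G$. Inside them we replace it by Theorem \ref{cell}. The smallness required of $\eps,\eta$ does not depend on $M$.

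\emph{Step 4. Truncation.}
Let $\delta>0$ and take $M\ge1/\delta$. Choose a smooth $\phi$ with $|\nabla\phi|\le\delta$, such that $\phi>|h-\bar h|$ on $\Pi$ and $\phi<0$ outside a cube of side $CM$. Outside $\Pi$ replace $h$ by
\[
\bar h+\max\big\{-\phi_+,\ \min\{h-\bar h,\ \phi_+\}\big\}.
\]
After adding a small generic constant to $\phi$, this function is piecewise smooth. Its gradient either equals $\nabla h$ or is within $\delta$ of $\nabla\bar h$.

We have thus replaced $\bar z_\beta$ on a cube. The values lie in $\K$, in a fixed compact subset of $\mathcal G$, or within $C\delta$ of $\bar z_\beta$. The sets $\E$ fill a fraction of the cube that is bounded below independently of $\delta$.

\emph{Step 5. Nearby states.}
Let $z\in\M_\eta$ be near $\bar z_{2\beta_0}$, and let $\eps,\eta$ be small. By \eqref{rot}, the value of $A\cdot q$ at $R_dz$ is a positive multiple of
\[
A\cdot q+d\,(A\cdot p-\eps^2B\cdot q)-\eps^2d^2B\cdot p .
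\]
It vanishes for some small $d$, and then $B\cdot p$ vanishes too. It follows that $R_dz=L_*\bar z_\beta$, with $\beta$ near $2\beta_0$ and $L$ near $\Id$. Indeed, the columns of $L$ are $Xe_1$, $Xe_2$ and $A/(A\cdot p)$, evaluated at $R_dz$.

Push the field of Step 4 forward by
\[
\Xi(x)=Lx+\sum_Q\phi_Q(x)(\Id-L)(x-x_Q).
\]
Here $x_Q$ is the center of the cell $Q$, and $\phi_Q\in C_0^\infty(\operatorname{int}Q)$ equals $1$ near $\E$. We have $|D\Xi-\Id|\le C|L-\Id|$. Since $\Xi$ is a translation on each $\E$, the values in $\K$ are unchanged. If $Y$ is small, the good values stay in a fixed compact subset of $\mathcal G$. The other values are within $C\delta$ of $R_dz$.

Finally apply $R_d^{-1}$, and choose $\delta$, depending on $z$, so that these last values lie in $Y$.
\end{proof}

\subsection{Choice of the constants}\label{const}
We match the two cases so that the good states of each can be laminated into the set $Y$ of the other.

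In Case I, choose $T$ so that $J^2>84C_0^3$, and then an admissible $\beta_0>84C_0^3$. Theorem \ref{stage} gives $Y_1$ and $\CC_1$. Let $\bar z_1$ be the center of $Y_1$.

In Case II we rescale by the map $(p,q,A,B)\mapsto(p,q/\mu,A,B/\mu)$, where $\mu^2=7C_0$. It preserves $\M_\eta$, takes $\K_{\eps/\mu,\eta}$ to $\K_{\eps,\eta}$, and intertwines the corresponding groups. It multiplies $G$, $\rho$ and $\Delta$ by $\mu^2$. So Theorem \ref{stage} holds for an open neighborhood $Y_2$ of a state $\bar z_2$ with
\[
\bar G=7C_0\Id,\qquad\bar\rho>\kappa/25,\qquad\bar\Delta=7C_0,
\]
and for a compact set
\[
\CC_2\subset\{\|G\|<7C_0^2,\ \ 42C_0^2<\rho<84C_0^3\}.
\]
These last bounds do not depend on $\kappa$.

By Lemma \ref{leaf}(c), $\kappa$ can be arbitrarily large. We take it so large that $z\prec\bar z_2$ for all $z\in\CC_1$, with $\ell=6C_0$ in \eqref{prec}. Conversely, $z\prec\bar z_1$ for all $z\in\CC_2$, with $\ell$ slightly less than $\rho$. These relations persist on compact neighborhoods $\CC_i'$ of $\CC_i$. By \eqref{target}, both $\bar z_i$ satisfy the eigenvector condition of Theorem \ref{reduce}.

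Now fix $\eps>0$ small enough for both cases of Theorem \ref{stage}. Then fix $\eta>0$ small enough for them and for Theorem \ref{reduce}, applied to $(\CC_1',Y_2)$ and to $(\CC_2',Y_1)$. Put
\[
\mathcal Y=\GG(Y_1\cup Y_2)\cap\M_\eta .
\]

\subsection{Proof of Theorem \ref{main}}
\emph{Step 1. One round.}
Let $z\in\mathcal Y$. Apply Theorem \ref{stage}, after moving $z$ into $Y_1\cup Y_2$ by an element of $\GG$. By Lemma \ref{freeze}, make the field piecewise constant on the second and third sets, with values in $\GG\CC_i'$ and $\mathcal Y$. Then apply Theorem \ref{reduce} to the values in $\GG\CC_i'$.

Thus $z$ can be replaced on any $O$ by a field of the following kind. On an open set of measure at least $c_*|O|$, it is smooth with values in $\K$. On the rest of $O$, it is piecewise constant with values in $\mathcal Y$. All its values lie in a bounded set independent of $z$ and $O$.

\emph{Step 2. Iteration.}
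Let $P$ have the rows $\eta^{-1/2}e_3$ and $\eps e_1$. Write $\bar U=(\eta^{-1/2}\bar u,\eps\bar v)$. With $J$ and $\beta_0$ from Case I, put $\bar w=x_2+Jx_1$. If $r_0$ is small, the field
\[
(\nabla\bar u,\ \nabla\bar v,\ 2\beta_0\nabla\bar v\times\nabla\bar w,\ \nabla\bar w\times\nabla\bar u)
\]
has values in $Y_1\cap\M_\eta$. Divide $\Omega$, up to a null set, into disjoint open cubes of diameter less than $\delta'$. By Lemma \ref{freeze}, replace this field on each cube by a piecewise constant field $Z_0$ with values in $Y_1$.

Given $Z_j$, obtain $Z_{j+1}$ by applying Step 1 on each of its remaining constant pieces with value in $\mathcal Y$. The fields are uniformly bounded, and the open sets on which they lie in $\K$ are never changed again. In each cube, the fraction not yet covered by these sets is at most $(1-c_*)^j$.

Hence $Z_j$ converges a.e.\ to a piecewise smooth field satisfying \eqref{pdr}. The map $U=(\eta^{-1/2}u,\eps v)$ is a weak solution of \eqref{MSS}. It has bounded gradient, and agrees with $\bar U$ outside the open cubes. For small $\delta'<\delta$ this proves (a) and (b).

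\emph{Step 3. Failure of stationarity.}
Any ball of radius $\delta$ in $\Omega$ contains an open piece $O$ on which $Z_0$ equals a constant $z\in Y_1$, and on which the final field replaces $z$. So $U$ agrees on $\partial O$ with an affine map $U_0$.

Suppose that $U$ is stationary in this ball. By \eqref{MSS} and \eqref{inner},
\[
\dv\big(\sqrt{\det g}\;D(U-U_0)\,g^{-1}\big)=0 .
\]
Testing with $U-U_0$ on $O$ gives $U=U_0$ there. The final field is then constant on $O$, with its value in $\K$. Its mean over $O$ is $z$, so $z\in\K\cap Y_1$. For small $\eps$ and $\eta$, formula \eqref{K} gives $|A|\le2$ on $\K\cap Y_1$. But $|A|>\beta_0>2$ on $Y_1$. This contradiction proves (c). \qed

\end{document}
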